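\documentclass[12pt,leqno,fleqn]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\ave}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title[Endpoint Bounds for Polynomial Ergodic Means]{Convergence and Divergence of Polynomial Ergodic Means near $L\log\log\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer polynomial $P$ and every $f\in L\log\log\log L$, the logarithmic means of $f(T^{P(n)}x)$ converge almost everywhere, and the ordinary means converge at almost all scales. For the squares, both statements fail in $L(\log\log\log L)^\alpha$ for every $\alpha<1$. The positive results rest on a bound for high exponent averages of Ramanujan sums.
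\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks how close to $L^1$ the pointwise ergodic theorem along a polynomial remains true. For logarithmic means along the squares, the threshold turns out to be three logarithms away. We first fix notation and review what is known.

Let $P\in\Z[n]$ have degree $d\geq2$, and let $T$ be an invertible measure preserving transformation of a probability space $(\Omega,\mu)$. The ordinary and the logarithmic means along $P$ are
\[
\sA_Nf=\frac1N\sum_{n=1}^N f\circ T^{P(n)},\qquad
\sL_Nf=\frac1{\log N}\sum_{n=1}^N\frac{f\circ T^{P(n)}}{n}.
\]
They are related by
\begin{equation}\label{Abel}
(\log N)\,\sL_Nf=\sA_Nf+\sum_{K<N}\frac{\sA_Kf}{K+1}.
\end{equation}
Bourgain proves the following in \cite{B89}.

\begin{theorem}\label{Thm:B}
If $f\in L^p(\mu)$ for some $p>1$, then $\sA_Nf$ converges almost everywhere.
\end{theorem}

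Buczolich and Mauldin \cite{BM} show that this is false for the squares when $p=1$. LaVictoire \cite{LaV} extends their construction to higher powers and to arbitrary subsequences of the means:

\begin{theorem}\label{Thm:LaV}
Let $P(n)=n^d$, let $T$ be ergodic and $\mu$ nonatomic, and let $\mathcal S\subset\mathbb N$ be infinite. Then there is $f\in L^1(\mu)$ for which $(\sA_Nf)_{N\in\mathcal S}$ diverges on a set of positive measure.
\end{theorem}

These theorems leave the problem of locating the transition between $L^1$ and $\bigcup_{p>1}L^p$. For means along the primes, Trojan \cite{Tro} proves convergence in $L(\log L)^2\log\log L$, and Lacey, Mousavi and Rahimi \cite{LMR} remove one logarithm under the generalized Riemann hypothesis. Mousavi \cite{Mou} treats the squares of primes, proving divergence in $L^1$ and convergence in an Orlicz class. We know of no published result for polynomials in which the convergence and divergence classes meet, for any method of summation.

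To state our results, put
\[
\Log_3t=\log\log\log\big(t+e^{e^e}\big),\qquad \Log_4t=\log(e+\Log_3t),
\]
and let $L(\log\log\log L)^\alpha$ consist of those $f$ with $\int|f|(\Log_3|f|)^\alpha d\mu<\infty$. We prove the following two theorems.

\begin{theorem}\label{Thm:Conv}
Let $P$ and $T$ be as above, and let $f\in L\log\log\log L$. Then there is $f^*\in L^1(\mu)$ such that each of the following holds almost everywhere.
\begin{itemize}
\item[(a)] $\sL_Nf\to f^*$.
\item[(b)] $\frac1{\log M}\sum_{N\leq M}\frac1N|\sA_Nf-f^*|\to0$. Thus $\sA_Nf(x)\to f^*(x)$ outside a set of $N$, depending on $x$, of logarithmic density zero.
\item[(c)] $\sA_{N_j}f\to f^*$, for any given sequence with $N_1\geq2$ and $N_{j+1}\geq N_j^{1+\delta}$, where $\delta>0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{Thm:Div}
Let $P$ be quadratic, or let $P(n)=n^d$. Let $T$ be aperiodic and $(\Omega,\mu)$ standard. Suppose that $\psi\geq1$ is nondecreasing and that $\psi(t)=o(\Log_3t/\Log_4t)$ as $t\to\infty$. Then there is $f\geq0$ with $\int f\psi(f)\,d\mu<\infty$ and
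\[
\limsup_{M\to\infty}\ \min_{M\leq N\leq M^2}\sA_Nf=\infty\qquad\text{almost everywhere}.
\]
\end{theorem}

For this $f$, statement (b) fails, as does (a) by \eqref{Abel}, and so does (c) for $N_j=2^{2^j}$. Hence:

\begin{corollary}
Let $P$ be quadratic or a pure power, and let $T$ be aperiodic on a standard probability space. Then $\sL_Nf$ converges almost everywhere for all $f\in L(\log\log\log L)^\alpha$ if and only if $\alpha\geq1$. The same is true of $\sA_Nf$ along $N=2^{2^j}$.
\end{corollary}

In particular, Theorem \ref{Thm:B} itself fails for the squares in $L(\log\log\log L)^\alpha$ when $\alpha<1$. Three points are not settled here. We do not prove that the full sequence $\sA_Nf$ converges in $L\log\log\log L$. We do not decide whether the factor $\Log_4$ is needed in Theorem \ref{Thm:Div}. And we prove no divergence result for general polynomials of degree at least three.

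Our starting point is an idea of Kesler \cite[Lemma 5]{Kes}, which has a precursor in Bourgain \cite{B93}. A sum of Ramanujan sums with denominators up to $Q$ has a $k$th moment that can be computed on any interval of length $Q^{O(k)}$. By H\"older's inequality with large $k$, an oscillatory arithmetic kernel can then be replaced by a positive one. Kesler uses this for discrete spherical means, with $k$ fixed and a small power lost. Near $L^1$ no such loss is affordable. We let $k$ grow with the logarithm of the height of $f$, and we apply the moment bound only to pieces of $f$ that do not concentrate on any residue class. This is done in \S\ref{S:Dec} and \S\ref{S:Pos}. The resulting positive model is a mixture of many different periods, and \S\ref{S:Union} controls its level sets on intervals far shorter than the common period. Theorem \ref{Thm:Conv} is proved in \S\ref{S:Weak} and Theorem \ref{Thm:Div} in \S\ref{S:Div}.

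\section{Decomposing Polynomial Means}\label{S:Dec}

Except when deducing Theorems \ref{Thm:Conv} and \ref{Thm:Div}, we work on $\Z$, where
\[
\sA_Nf(x)=\frac1N\sum_{n=1}^Nf(x-P(n)).
\]
After a reflection, the leading coefficient $a_d$ of $P$ is positive. The letters $A$ and $c$ denote large and small positive constants that depend only on $P$ and may change from line to line. We write $e(t)=e^{2\pi it}$ and $\hat f(\xi)=\sum_xf(x)e(-x\xi)$. The average of $g$ over an interval $I\subset\Z$ is $\ave g_I$. The mean of a periodic function $g$ is $\E g$, and the density of a periodic set $F$ is $\PP(F)$. Auxiliary randomness is denoted by $\mathbf E$ and $\mathbf P$. The reduced denominator of $\alpha\in\mathbb Q/\Z$ is $\den\alpha$, and $p$ is always a prime.

The symbol of $\sA_N$ and the associated complete sums are
\[
m_N(\xi)=\frac1N\sum_{n=1}^Ne(-\xi P(n)),\qquad S(\alpha)=\E_n\,e(-\alpha P(n)).
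\]
We use Weyl's inequality in the following form, see \cite[Proposition 4.3]{GT}. There is $c_0\in(0,1/d]$ such that, if $1\leq Q\leq N$ and $\xi$ is at distance more than $Q/N^d$ from every fraction with denominator at most $Q$, then $|m_N(\xi)|\leq AQ^{-c_0}$. Letting $N\to\infty$ gives
\begin{equation}\label{Est:S}
|S(\alpha)|\leq A(\den\alpha)^{-c_0}.
\end{equation}
We also use Weil's bound $|S(b/p)|\leq Ap^{-1/2}$ for $p\nmid b$, and the large sieve inequality
\begin{equation}\label{Est:LS}
\sum_{z\in J}\Big|\sum_{\den\beta\leq Q}u_\beta e(\beta z)\Big|^2\leq(|J|+Q^2)\sum_\beta|u_\beta|^2
\end{equation}
for intervals $J$. Both are in \cite{IK}.

The real variable part of the kernel of $\sA_N$ is
\[
\kappa_N(x)=\big|\{t\in[0,1]:\lfloor a_d(Nt)^d\rfloor=x\}\big|.
\]
This is a probability measure on $x\geq0$. It is nonincreasing there, with $\kappa_N(0)\leq1/N$ and $\kappa_N(x)\leq A(x+1)^{1/d-1}/N$. Splitting the sum at $x=1/\|\beta\|$ and summing by parts in the tail gives
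\begin{equation}\label{Est:kappa}
|\hat\kappa_N(\beta)|\leq A(N^d\|\beta\|)^{-1/d}.
\end{equation}
For a finite set $\Sigma\subset\mathbb Q/\Z$, the arithmetic part is $\nu_\Sigma(x)=\sum_{\alpha\in\Sigma}S(\alpha)e(\alpha x)$. The next lemma is the usual circle method approximation, as in \cite{B89}, with some freedom in the choice of $\Sigma$.

\begin{lemma}\label{L:Circle}
Let $2\leq Q\leq R$ and $N\geq R^5$. Suppose that $\Sigma$ contains all fractions with denominator at most $Q$ and none with denominator above $R$. Then
\[
\|\sA_Nf-(\nu_\Sigma\kappa_N)*f\|_{\ell^2}\leq AQ^{-c_0}\|f\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
The second operator has symbol $\sum_{\alpha\in\Sigma}S(\alpha)\hat\kappa_N(\xi-\alpha)$. Fix $\xi$, and let $\alpha$ be a point of $\Sigma$ nearest to $\xi$. The other points are at distance at least $1/(2R^2)$ from $\xi$, so by \eqref{Est:kappa} they contribute $O(R^3/N)$.

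If $\den\alpha\leq Q$ and $\|\xi-\alpha\|\leq Q/N^d$, then splitting $n$ into classes modulo $\den\alpha$ and comparing each sum with an integral gives
\[
m_N(\xi)=S(\alpha)\hat\kappa_N(\xi-\alpha)+O(Q^2/N).
\]
Otherwise Weyl's inequality applies to $m_N(\xi)$, and $S(\alpha)\hat\kappa_N(\xi-\alpha)=O(Q^{-c_0})$ by \eqref{Est:S} or \eqref{Est:kappa}.
\end{proof}

We also need complete sums conditioned on the value of $P(n)$ modulo an integer $W$. Let $\sigma_W(v)$ be the density of $\{n:P(n)\equiv v\bmod W\}$. For $0\leq v<W$ with $\sigma_W(v)>0$, put
\[
S_v(\beta)=\E_n\Big[e\Big(-\beta\,\frac{P(n)-v}{W}\Big)\ \Big|\ P(n)\equiv v\bmod W\Big].
\]

\begin{lemma}\label{L:Gauss}
Let $p_0\geq2$ and $r\geq1$ be integers, let $W_0=\operatorname{lcm}(1,\dots,p_0)$, and let $W=(W_0r)^{8d}$. There is a multiplicative function $\rho\geq0$ such that
\[
\sum_{0\leq v<W}\sigma_W(v)|S_v(\beta)|^2\leq\rho(\den\beta)\qquad\text{for all }\beta\in\mathbb Q/\Z,
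\]
and such that, for every prime $p$ and every $\Lambda\geq\max(40d,\log p_0)$,
\begin{equation}\label{Est:rho}
\sum_{l\geq1}\rho(p^l)\,p^{2l/\Lambda}\leq\frac A{p_0}\min\Big(1,\frac{p_0}p\Big)^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the sum over $v$ is a product over the prime powers $p^l\,\|\,\den\beta$. If $p^s\,\|\,W$, the factor at $p$ is
\begin{equation}\label{Local}
\E\Big|\E\big[e(bP(n)/p^{s+l})\ \big|\ P(n)\bmod p^s\big]\Big|^2,
\end{equation}
where $p\nmid b$ and $n$ is uniformly distributed in the $p$-adic integers $\Z_p$.

Suppose that $p^h\,\|\,P'(n)$. The same then holds throughout $n+p^{h+1}\Z_p$, and
\[
P(n+p^{h+1}t)=P(n)+p^{2h+1}\big(ut+p\,t^2P_1(t)\big)
\]
with $u$ a unit and $P_1\in\Z_p[t]$. By Hensel's lemma, the values of $P$ on $n+p^{h+1}\Z_p$ are uniformly distributed in a class modulo $p^{2h+1}$. If $2h+1<s+l$, such $n$ contribute nothing to the inner expectation in \eqref{Local}. Hence \eqref{Local} is at most the probability that $h\geq(s+l-1)/2$. Factoring $P'$ over an algebraic closure of $\mathbb Q_p$ shows that $|P'(n)|_p\leq\theta$ has probability at most $A\theta^{1/(d-1)}$. So \eqref{Local} is at most $Ap^{-(s+l-1)/2d}$.

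If $p\mid W$, take this bound as $\rho(p^l)$. Here $p^s\geq\max(p,p_0^{1/2})^{8d}$, so the sum in \eqref{Est:rho} is at most $A\max(p,p_0^{1/2})^{-3}$, which suffices.

If $p\nmid W$, then $s=0$ and $p>p_0$. In this case \eqref{Local} is also at most $A/p$. For $l=1$ this is Weil's bound, and for $l\geq2$ it holds because only those $n$ with $p\mid P'(n)$ contribute. Take $\rho(p^l)=A\min(p^{-1},p^{-(l-1)/2d})$. The sum in \eqref{Est:rho} is then at most $Ap^{-1+\eta}$ with $\eta=(4d+2)/\Lambda$. Since $\eta\leq1/4$ and $p_0^\eta\leq A$, the lemma follows.
\end{proof}

\section{New Positive Approximations to $\sA_N$}\label{S:Pos}

In this section we replace the oscillatory factor $\nu_\Sigma$ by positive periodic functions of small period. We start with the estimate for high exponent averages of the Ramanujan sums $c_q(x)=\sum_{\den\beta=q}e(\beta x)$.

\begin{lemma}\label{L:Ram}
Let $L,\Lambda\geq2$, $Q\geq16$ and $0<\epsilon<1$. Let $\pi$ be a probability measure on an interval $J$ with $|J|\geq e^{4\Lambda L}Q^8$, and suppose that
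\begin{equation}\label{Spread}
\pi(z)\leq\frac{e^L}{|J|},\qquad\pi(z+q\Z)\leq q^{1/\Lambda-1}\qquad\text{for all }z\in\Z,\ q\leq Q.
\end{equation}
Let $\rho\geq0$ be multiplicative, put $b_p=2\epsilon^{-1}\sum_{l\geq1}\rho(p^l)p^{2l/\Lambda}$, and suppose that
\begin{equation}\label{Hyp:b}
\sup_pb_p+\sum_pb_p^2\leq\frac1{2\Lambda L}.
\end{equation}
Then
\[
\sum_{2\leq\den\beta\leq Q}\rho(\den\beta)\,|\hat\pi(\beta)|^2\leq A\epsilon\log\log Q.
\]
\end{lemma}

\begin{proof}
It is enough to show, for $2\leq R\leq Q$, that the denominators $q\leq Q$ with $R\leq q<R^2$ contribute at most $4\epsilon$. For these $q$ define the real functions
\[
\phi_q=\epsilon^{-1}R^{1/\Lambda}\rho(q)\,\pi*c_q,\qquad\phi=\sum_q\phi_q.
\]
The contribution in question equals $\epsilon R^{-1/\Lambda}\sum_z\pi(z)\phi(z)$.

We have $|c_q(x)|\leq\sum r1_{r\mid x}$, where the sum is over the $2^{\omega(q)}$ divisors $r$ of $q$ for which $q/r$ is squarefree. So \eqref{Spread} gives $|\pi*c_q|\leq2^{\omega(q)}q^{1/\Lambda}$, and therefore
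\begin{equation}\label{Est:phiq}
\|\phi_q\|_\infty\leq\prod_{p^l\|q}2\epsilon^{-1}\rho(p^l)p^{2l/\Lambda}\leq1.
\end{equation}

Let $k$ be the least even integer with $k\geq\Lambda L/\log R$. Then
\[
k\leq2\Lambda L,\qquad e^{L/k}\leq R^{1/\Lambda},\qquad R^{4k}\leq|J|.
\]
Expand $\phi^k$ into at most $R^{2k}$ products $\phi_{q_1}\cdots\phi_{q_k}$. Each is bounded by $1$ and has period at most $R^{2k}$, so $\langle\phi^k\rangle_J\leq\E\phi^k+2$. A product has mean zero if some prime divides exactly one of $q_1,\dots,q_k$. By \eqref{Est:phiq} and \eqref{Hyp:b},
\[
\E\phi^k\leq\prod_p\Big(1+\sum_{i\geq2}\binom kib_p^i\Big)\leq\prod_p(1+k^2b_p^2)\leq e^k.
\]
H\"older's inequality and the first bound in \eqref{Spread} now give
\[
\sum_z\pi(z)\phi(z)\leq e^{L/k}\langle\phi^k\rangle_J^{1/k}\leq4R^{1/\Lambda}.\qedhere
\]
\end{proof}

Lemma \ref{L:Ram} plays the role that the arithmetic level-$d$ inequality plays in the work of Green and Sawhney \cite{GS}. We shall arrange \eqref{Spread} by a greedy decomposition, of the kind called a spread approximation in extremal set theory \cite{KZ}.

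Let $\mathcal C(w)$ be the cone of nonnegative linear combinations of indicators of residue classes with modulus at most $e^w$. Given an integer $X$, let $\mathcal I_X$ be the partition of $\Z$ into the intervals $[kX,(k+1)X)$, and put
\[
K_N(I,I')=\frac1X\sum_{x\in I}\sum_{y\in I'}\kappa_N(x-y),\qquad I,I'\in\mathcal I_X.
\]
This depends only on the integer $k$ for which $I=I'+kX$. As a function of $k$ it has sum $1$, vanishes for $k<0$, and is nonincreasing for $k\geq1$.

\begin{theorem}\label{Thm:Model}
There is a constant $A$ with the following property. Let $H\geq16$ and $2\leq m\leq H$, put
\[
w=(m\log\log H)^A\log H,
\]
and let $X\geq e^w$ be an integer. Let $f$ be finitely supported with $0\leq f\leq H$. Then there are $G_I\in\mathcal C(w)$, for $I\in\mathcal I_X$, with $\E G_I\leq\ave f_I$, such that for every $N\geq X^2$
\[
\sA_Nf(x)\leq2+\sum_{I'}K_N(I,I')G_{I'}(x)+R_N(x)\qquad(x\in I\in\mathcal I_X),
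\]
where $R_N\geq0$ and $\|R_N\|_{\ell^1}\leq A\|f\|_{\ell^1}/m$.
\end{theorem}

\begin{proof}
\emph{Parameters.} Put
\begin{gather*}
Q_0=H^{1/c_0},\qquad L=\log(4HQ_0^2),\qquad\epsilon=(m\log L)^{-4},\\
\Lambda=A_1\log(L/\epsilon),\qquad p_0=\lceil A_2\Lambda L/\epsilon^2\rceil.
\end{gather*}
First choose $A_2$ so that \eqref{Est:rho} implies \eqref{Hyp:b}. Then choose $A_1$ so that $\Lambda\geq\max(40d,\log p_0)$. Let $W_0=\operatorname{lcm}(1,\dots,p_0)\leq e^{2p_0}$, and put
\[
w_0=8d(2p_0+\Lambda L),\qquad Q=e^{3w_0/c_0},\qquad R=e^{w_0}Q.
\]
Since $\log\log Q\leq Am\log L$, we have
\begin{equation}\label{Est:eps}
(\epsilon\log\log Q)^{1/2}\leq A/m.
\end{equation}
If the exponent in the definition of $w$ is large enough, then $X\geq R^{20d}$. This implies every lower bound on $X$ that is needed below.

\emph{Decomposition of $f$.} Fix $I'\in\mathcal I_X$, and suppose that $\ave f_{I'}>Q_0^{-2}$. To each class $a+W\Z$ whose modulus has the form $W=(W_0r)^{8d}\leq X$, attach the number
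\[
\theta=\frac WX\sum_{y\in I'\cap(a+W\Z)}f(y)\leq2H.
\]
Choose a class that maximizes $r^{-1/\Lambda}\theta$. The average of $\theta$ over the classes with $r=1$ is $\ave f_{I'}$, so the chosen class has $\theta\geq r^{1/\Lambda}Q_0^{-2}$. Hence $r\leq e^{\Lambda L}$ and $W\leq e^{w_0}$.

Call $h=f1_{I'\cap(a+W\Z)}$ a \emph{piece of modulus $W$}. Define the probability measure
\[
\pi(z)=\frac W{X\theta}\,h(a+Wz).
\]
It is supported in an interval $J$ with $X/W\leq|J|\leq2X/W$, and $\pi(z)\leq e^L/|J|$. For $q\leq Q$, the classes of modulus $Wq^{8d}$ took part in the maximization. Therefore $\pi(z+q^{8d}\Z)\leq q^{1/\Lambda-8d}$, and summing over $q^{8d-1}$ such classes gives \eqref{Spread}.

Subtract $h$ from $f$, and repeat for as long as the average over $I'$ exceeds $Q_0^{-2}$. The support shrinks at each step, so the process ends. Doing this for every $I'$ gives
\[
f=f_0+\sum_{1\leq W\leq e^{w_0}}f_W,
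\]
where $f_W$ is the sum of all pieces of modulus $W$, and $f_0\geq0$ has $\ave{f_0}_{I'}\leq Q_0^{-2}$ for every $I'$.

\emph{Approximation of the kernel.} Let $\nu_0=\nu_\Sigma$ for $\Sigma=\{\den\alpha\leq Q_0\}$, and let $\nu_W=\nu_\Sigma$ for $\Sigma=\{\den(W\alpha)\leq Q\}$. All these functions are bounded by $R^2$. By Lemma \ref{L:Circle},
\[
\sA_Nf=(\nu_0\kappa_N)*f_0+\sum_W(\nu_W\kappa_N)*f_W+E,\qquad\|E\|_{\ell^2}\leq AH^{-1}\|f\|_{\ell^2}.
\]
We use $|E|\leq1+|E|^2$ and put $|E|^2$ into $R_N$. This is permitted because $\|E\|_{\ell^2}^2\leq A\|f\|_{\ell^1}/H$.

Next, for $x\in I$ and $y\in I'$, replace $\kappa_N(x-y)$ by $K_N(I,I')/X$. The total variation of $\kappa_N$ is at most $2/N$. The error therefore has $\ell^1$ norm at most $8R^2XN^{-1}\|f\|_{\ell^1}\leq\|f\|_{\ell^1}/m$, and it also goes into $R_N$. After this replacement, $f_0$ contributes at most $1$, since $|\nu_0|\leq Q_0^2$. A piece $h$ of modulus $W$ on $I'$ contributes $K_N(I,I')g_h(x)$, where
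\[
g_h(x)=\frac1X\sum_yh(y)\nu_W(x-y).
\]

\emph{The contribution of a piece.} Summing first over those $\alpha$ with $W\alpha=\beta$ gives
\[
\nu_W(v+Wz)=W\sigma_W(v)\sum_{\den\beta\leq Q}S_v(\beta)e(\beta z)\qquad(0\leq v<W).
\]
Consequently
\[
g_h(a+v+Wz)=\theta\,\sigma_W(v)\sum_{\den\beta\leq Q}S_v(\beta)\hat\pi(\beta)e(\beta z).
\]
The term $\beta=0$ is $G_h(x)=\theta\sigma_W(x-a)$. It lies in $\mathcal C(w)$ and has mean $\theta/W=\ave h_{I'}$.

To bound the other terms, fix $I\in\mathcal I_X$. For each $v$, the condition $a+v+Wz\in I$ confines $z$ to an interval of length at most $2X/W$, and $X/W\geq Q^2$. We apply the Cauchy--Schwarz inequality and \eqref{Est:LS} in $z$, and then the Cauchy--Schwarz inequality and Lemma \ref{L:Gauss} in $v$. This gives
\begin{align*}
\ave{|g_h-G_h|}_I&\leq A\frac\theta W\sum_v\sigma_W(v)\Big(\sum_{2\leq\den\beta\leq Q}|S_v(\beta)\hat\pi(\beta)|^2\Big)^{1/2}\\
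&\leq A\ave h_{I'}\Big(\sum_{2\leq\den\beta\leq Q}\rho(\den\beta)|\hat\pi(\beta)|^2\Big)^{1/2}.
\end{align*}
By Lemma \ref{L:Ram} and \eqref{Est:eps}, the right side is at most $A\ave h_{I'}/m$.

Let $G_{I'}$ be the sum of $G_h$ over the pieces on $I'$. Since $\sum_IK_N(I,I')=1$, replacing every $g_h$ by $G_h$ produces an error of $\ell^1$ norm at most $A\|f\|_{\ell^1}/m$. This completes the proof.
\end{proof}

\section{Unions of Residue Classes in Short Intervals}\label{S:Union}

The period of a function in $\mathcal C(w)$ may be as large as $\exp(ce^w)$. We need to control its level sets on intervals whose length is closer to $e^w$. This is an arithmetic form of a question of Linial and Nisan \cite{LN}. Following Bazzi \cite{Baz} and Razborov \cite{Raz}, we look for a low frequency $L^2$ approximation to $1_F$ that vanishes off $F$. The bounds in those papers are quadratic in the parameter corresponding to $w$, which would cost us one logarithm in Theorem \ref{Thm:Conv}. We obtain an almost linear bound by analytic continuation in a noise parameter.

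\begin{prop}\label{P:Union}
Let $w\geq2$ and $0<\epsilon<1/2$, and let $F$ be a union of residue classes with moduli at most $e^w$. If $I$ is an interval with $\log|I|\geq A\epsilon^{-3}w\log^4(w/\epsilon)$, then
\[
\ave{1_F}_I\geq(1-\epsilon)\PP(F).
\]
\end{prop}

\begin{proof}
We may assume that $F$ is nonempty, so that $\PP(F)\geq e^{-w}$. List the classes in some order. Let $W_t$ be the modulus of the $t$th class, and let $F_t$ be the part of that class not covered by earlier ones. For periodic $g$, write $\|g\|^2=\E|g|^2$, and let $\Delta_qg$ be the part of the Fourier expansion of $g$ with denominator exactly $q$. Consider the Dirichlet polynomial
\[
G_z=\sum_t\sum_q\operatorname{lcm}(W_t,q)^{-z}\Delta_q1_{F_t}=\sum_nn^{-z}g_n.
\]
The frequencies of $g_n$ have denominators dividing $n$.

\emph{Real $z$.} For $\sigma>0$ let $D=\prod_{p\leq e^w}p^{v_p}$, where the $v_p$ are independent and $\mathbf P(v_p\geq l)=p^{-l\sigma}$. Then $\mathbf P(q\mid D)=q^{-\sigma}$ whenever all prime factors of $q$ are at most $e^w$. The operator $E_D=\sum_{q\mid D}\Delta_q$ averages over classes modulo $D$, and
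\[
G_\sigma=\mathbf E\sum_t1_{W_t\mid D}\,E_D1_{F_t}.
\]
If $W_t\mid D$, then $E_D1_{F_t}$ vanishes off the $t$th class. Hence $0\leq G_\sigma\leq1_F$. As this holds for all $\sigma>0$, every $g_n$ vanishes off $F$. Moreover $\E G_\sigma\geq e^{-\sigma w}\PP(F)$, so
\begin{equation}\label{Est:Real}
\|G_\sigma-1_F\|^2\leq\sigma w\,\PP(F).
\end{equation}

\emph{Complex $z$.} Let $z=\sigma+i\theta$ with $\sigma>0$, and put $\theta_*=\min(|\theta|,3)$. We claim that
\begin{equation}\label{Est:Complex}
\|G_z\|^2\leq\exp(w\theta_*^2/\sigma)\,\PP(F).
\end{equation}
Write $W_t=\prod p^{a_p}$. Define $Y_t=\prod_pY_{t,p}$, where $Y_{t,p}=1$ if $v_p\geq a_p$, and
\[
Y_{t,p}=p^{-z(a_p-v_p-1)}\,\frac{p^{-z}-p^{-\sigma}}{1-p^{-\sigma}}\qquad\text{if }v_p<a_p.
\]
Given $v_p\geq l$, the event $v_p=l$ has probability $1-p^{-\sigma}$. Downward induction on $l$ therefore gives $\mathbf E[Y_{t,p}\mid v_p\geq l]=p^{-z(a_p-l)_+}$. It follows that
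\[
\mathbf E[1_{q\mid D}Y_t]=q^{i\theta}\operatorname{lcm}(W_t,q)^{-z}.
\]
So $G_z$ has the same norm as $\mathbf E\,E_D\sum_tY_t1_{F_t}$. Since the $F_t$ are disjoint,
\[
\|G_z\|^2\leq\sum_t\mathbf E|Y_t|^2\,\PP(F_t).
\]
The event $v_p<a_p$ has probability at most $\sigma a_p\log p$, and on it
\[
|Y_{t,p}|\leq\frac{|p^{-i\theta}-1|}{p^\sigma-1}\leq\frac{\theta_*}\sigma.
\]
Thus $\mathbf E|Y_t|^2\leq\prod_p(1+a_p(\log p)\theta_*^2/\sigma)\leq\exp(w\theta_*^2/\sigma)$, which proves \eqref{Est:Complex}.

\emph{Truncation.} We use Ingham's cutoff \cite{Ing}. Let $U_j$ be independent and uniform on $[0,1]$. Put $U=\frac12+\sum_{j\geq1}\lambda_jU_j$, where $\lambda_j=c/(j\log^2(j+1))$ and $\sum\lambda_j\leq\frac12$. Let $\chi$ be the distribution function of $U$, so that $\chi=1$ on $[1,\infty)$, and let $\Phi(\zeta)=\mathbf Ee^{-\zeta U}$. At $\zeta=\alpha+i\beta$, the $j$th factor of $\Phi$ has modulus at most $\max(1,e^{-\lambda_j\alpha})\min(1,2/(\lambda_j|\beta|))$. Hence
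\[
|\Phi(\alpha+i\beta)|\leq A\max(1,e^{-\alpha})\,e^{-3\Theta(\beta)},\qquad\Theta(\beta)=\frac{c_1|\beta|}{\log^2(10+|\beta|)},
\]
for an absolute $c_1\in(0,1)$. The function $\Theta$ increases with $|\beta|$.

Set $s=\epsilon^2/w$, $k=A_3\epsilon^{-3}w\log^4(w/\epsilon)$ and $\delta=c_1/\log^2(10+3k)$. For large $A_3$ we have $k\delta^2\geq w$. Also $\delta k\theta_*\leq\Theta(k\theta)$ for all real $\theta$. Define
\[
V=\sum_nn^{-s}\Big(1-\chi\Big(\frac{\log n}k\Big)\Big)g_n.
\]
This function vanishes off $F$, and its frequencies have denominators at most $e^k$. By Laplace inversion,
\[
G_s-V=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=s/2}\Phi(k\zeta)\,G_{s-\zeta}\,\frac{d\zeta}\zeta.
\]
Move the contour to $\zeta=s/2-\delta\theta_*+i\theta$, $\theta\in\mathbb R$. The pole at $0$ is not crossed, and $|\zeta|\geq s/4$ on the new contour. There $|\Phi(k\zeta)|\leq Ae^{-2\Theta(k\theta)}$. Since $\operatorname{Re}(s-\zeta)>\delta\theta_*$, estimate \eqref{Est:Complex} gives
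\[
\|G_{s-\zeta}\|\leq e^{w\theta_*/\delta}\,\PP(F)^{1/2}\leq e^{\Theta(k\theta)}\,\PP(F)^{1/2}.
\]
Therefore $\|G_s-V\|\leq A(ks)^{-1}\PP(F)^{1/2}$. Together with \eqref{Est:Real}, this gives
\[
\|V-1_F\|\leq2\epsilon\,\PP(F)^{1/2}.
\]

\emph{Conclusion.} Since $V-1_F$ vanishes off $F$, we have $|\E V|\geq(1-2\epsilon)\PP(F)$. We also have $\|V\|^2\leq(1+2\epsilon)^2\PP(F)$. Let $|I|\geq e^{4k}$. The function $V$ has at most $e^{2k}$ frequencies, so summing geometric series gives
\[
|\ave V_I-\E V|\leq e^{2k}\|V\|/|I|\leq\epsilon\,\PP(F).
\]
By \eqref{Est:LS}, $\langle|V|^2\rangle_I\leq(1+\epsilon)\|V\|^2$. The Cauchy--Schwarz inequality now yields
\[
\ave{1_F}_I\geq|\ave V_I|^2/\langle|V|^2\rangle_I\geq(1-A\epsilon)\PP(F)
\]
for small $\epsilon$. Replacing $\epsilon$ by $\epsilon/A$ finishes the proof.
\end{proof}

Proposition \ref{P:Union} is a lower bound. It also yields upper bounds, because the average over $I$ of a function in $\mathcal C(w)$ is known.

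\begin{corollary}\label{C:Level}
Let $m\geq2$, $w\geq3$ and $u_1,\dots,u_m\in\mathcal C(w)$. If $I$ is an interval with $\log|I|\geq m^Aw\log^4w$, then
\[
\frac{|\{x\in I:\max_ju_j(x)\geq1\}|}{|I|}\leq2\,\PP\Big(\max_ju_j>\frac18\Big)+\frac Am\sum_j\E u_j.
\]
\end{corollary}

\begin{proof}
Let $r$ be the least integer with $2^{r-1}\geq m$, and let $\epsilon=(mr9^r)^{-1}$. Proposition \ref{P:Union} applies on $I$, with this $\epsilon$, to unions of classes with moduli at most $e^{2rw}$.

For $u=\sum_i\alpha_i1_{C_i}\in\mathcal C(w)$, let $F(u)$ be the random union in which the classes $C_i$ are included independently with probabilities $1-e^{-\alpha_i}$. Then $\mathbf E1_{F(u)}=1-e^{-u}$. We first show that
\begin{equation}\label{Est:Two}
\big|\langle1-e^{-u}\rangle_I-\E(1-e^{-u})\big|\leq2\epsilon\,\E u.
\end{equation}
The lower bound for $\langle1-e^{-u}\rangle_I$ follows by applying the proposition to $F(u)$. For the upper bound, write
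\[
1-e^{-u}=u-\int_0^1\sum_i\alpha_i\,\mathbf E1_{C_i\cap F(tu)}\,dt.
\]
Now use $\ave u_I\leq(1+\epsilon)\E u$, and apply the proposition to each $C_i\cap F(tu)$.

For each $j$ take $2r$ independent copies of $F(u_j)$, and let $B_j$ be the set of points lying in at least $r$ of them. It is a union of classes with moduli at most $e^{rw}$, and $\mathbf E1_{B_j}=\Gamma(u_j)$, where
\[
\Gamma(u)=\sum_{i=r}^{2r}\binom{2r}i(1-e^{-u})^ie^{-(2r-i)u}=\sum_{l=1}^{2r}\gamma_l(1-e^{-lu}),\qquad\sum_l|\gamma_l|\leq9^r.
\]
Note that $\Gamma(u)\leq\min(2u,(4u)^r)$, and that $\Gamma(u)\geq1/2$ for $u\geq1$.

Let $B=\bigcup_jB_j$ and $B_j'=B_j\cap\bigcup_{i<j}B_i$, so that $1_B=\sum_j1_{B_j}-\sum_j1_{B_j'}$. We estimate the first sum by applying \eqref{Est:Two} to each $lu_j$, and the second by Proposition \ref{P:Union}. The result is
\[
\mathbf E\ave{1_B}_I\leq\mathbf E\,\PP(B)+(4r9^r+2)\epsilon\sum_j\E u_j.
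\]
Finally, $\mathbf E1_B\geq1/2$ wherever $\max_ju_j\geq1$. Wherever $\max_ju_j\leq1/8$, we have $\mathbf E1_B\leq\sum_j(4u_j)^r\leq\frac4m\sum_ju_j$. The corollary follows.
\end{proof}

\section{New Weak Type Bounds for $\sup_j|\sB_j|$}\label{S:Weak}

Put $t_j=2^{2^j}$. For each $j\geq0$, let $\sB_j$ be any convex combination of the operators $\sA_N$ with $t_j\leq N<t_{j+1}$. No constant below depends on these choices. Theorem \ref{Thm:Conv} will follow from the next inequality.

\begin{theorem}\label{Thm:Max}
For all finitely supported $f:\Z\to\mathbb C$ and all $\lambda>0$,
\[
\Big|\Big\{\sup_j|\sB_jf|>\lambda\Big\}\Big|\leq A\sum_x\frac{|f(x)|}\lambda\Log_3\frac{|f(x)|}\lambda.
\]
\end{theorem}

We first prove weak type $(1,1)$ bounds at scales that are large in terms of the height of $f$.

\begin{prop}\label{P:Large}
Let $H\geq16$, and let $f$ be finitely supported with $0\leq f\leq H$. Then
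\[
\Big|\Big\{\sup_{j\in\mathcal J}\sB_jf>4\Big\}\Big|\leq A\|f\|_{\ell^1}
\]
in each of the following cases.
\begin{itemize}
\item[(i)] $|\mathcal J|\leq m$, where $2\leq m\leq H$, and $2^j\geq(m\log\log H)^A\log H$ for all $j\in\mathcal J$.
\item[(ii)] $\mathcal J=\{j:j\geq A\log H\}$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Take $w$ from Theorem \ref{Thm:Model}, and let $X$ be the least integer that is large enough for both that theorem and Corollary \ref{C:Level}. If the exponent in (i) is large, then $t_j\geq X^2$ for $j\in\mathcal J$. Taking convex combinations in Theorem \ref{Thm:Model} gives, for $x\in I\in\mathcal I_X$,
\[
\sB_jf(x)\leq2+u_{j,I}(x)+R^{(j)}(x),\qquad u_{j,I}=\sum_{I'}K^{(j)}(I,I')G_{I'}\in\mathcal C(w).
\]
Here $K^{(j)}$ is a convex combination of the $K_N$, and $\sum_{j\in\mathcal J}\|R^{(j)}\|_{\ell^1}\leq A\|f\|_{\ell^1}$. The set where some $R^{(j)}$ exceeds $1$ therefore has acceptable size. By Corollary \ref{C:Level},
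\[
\sum_I\Big|\Big\{x\in I:\max_ju_{j,I}(x)\geq1\Big\}\Big|\leq2X\sum_I\PP\Big(\max_ju_{j,I}>\frac18\Big)+\frac Am\sum_j\sum_IX\,\E u_{j,I}.
\]
The last term is at most $A\|f\|_{\ell^1}$. For the first, fix $x$ and regard $G_{I'}(x)$ as a sequence indexed by $I'$. By the monotonicity of $K_N$, the sequence $\max_ju_{j,I}(x)$ is at most a constant times its Hardy--Littlewood maximal function. Hence
\[
\#\Big\{I:\max_ju_{j,I}(x)>\frac18\Big\}\leq A\sum_{I'}G_{I'}(x).
\]
The mean in $x$ of the right side is at most $A\|f\|_{\ell^1}/X$, which proves (i).

(ii) Let $j_0=\min\mathcal J$, $Q_j=\lfloor2^{j/2}\rfloor$ and $W_j=Q_j!$. Then $t_j\geq W_j^5$ for $j\geq j_0$. For $\Sigma=W_j^{-1}\Z/\Z$, the function $\nu_\Sigma$ is $\nu^{(j)}=W_j\sigma_{W_j}$, which is nonnegative and has mean $1$. Define
\[
T_jf(x)=\sup_{J\ni x}\frac1{|J|}\sum_{y\in J}f(y)\nu^{(j)}(x-y),
\]
where $J$ runs over intervals that are unions of members of $\mathcal I_{W_j}$. The kernel $\kappa_N$ is a convex combination of the kernels $K^{-1}1_{[0,K)}$. In $(\nu^{(j)}\kappa_N)*f$, the terms with $K\geq W_j$ contribute at most $3T_jf$. The terms with $K<W_j$ form a kernel of $\ell^1$ norm at most $W_j/N$. By Lemma \ref{L:Circle},
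\[
\sB_jf\leq3T_jf+E_j,\qquad\|E_j\|_{\ell^2}\leq A2^{-cj}\|f\|_{\ell^2}.
\]

For a $W$-periodic function $\nu$ and $x\in I\in\mathcal I_W$, put $C_W^\nu f(x)=\frac1W\sum_{y\in I}f(y)\nu(x-y)$. On each $I$ this is a cyclic convolution. If an interval $J\ni x$ is a union of members of $\mathcal I_W$, then $\frac1{|J|}\sum_{y\in J}f(y)\nu(x-y)$ is the average of $C_W^\nu f$ over $J\cap(x+W\Z)$. Let $M_W$ be the uncentered maximal operator along classes modulo $W$, which is bounded on $\ell^2$ and of weak type $(1,1)$ uniformly in $W$. Since $W_j\mid W_{j+1}$,
\[
T_{j_0}f\leq M_{W_{j_0}}C_{W_{j_0}}^{\nu^{(j_0)}}f,\qquad
T_{j+1}f\leq T_jf+M_{W_{j+1}}C_{W_{j+1}}^{\nu^{(j+1)}-\nu^{(j)}}f.
\]
The first inequality shows that $T_{j_0}$ is of weak type $(1,1)$. All frequencies of $\nu^{(j+1)}-\nu^{(j)}$ have denominator above $Q_j$, so by \eqref{Est:S} the last term has $\ell^2$ norm at most $A2^{-cj}\|f\|_{\ell^2}$. Summing over $j$, we obtain
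\[
\sup_{j\geq j_0}\sB_jf\leq3T_{j_0}f+E,\qquad\|E\|_{\ell^2}^2\leq A2^{-2cj_0}H\|f\|_{\ell^1}\leq A\|f\|_{\ell^1}.
\]
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Max}]
By rescaling, it suffices to treat $f\geq0$ and one large constant value of $\lambda$. Fix a large $i_0$. For $i\geq i_0$ put $f_i=f1_{\{t_{i-1}<f\leq t_i\}}$. The rest of $f$ contributes at most $t_{i_0-1}$ to the supremum. On the support of $f_i$ we have $\log i\leq A\Log_3f$. So it is enough to show that
\begin{equation}\label{Goal}
\Big|\Big\{\sum_i\sup_j\sB_jf_i>3\Big\}\Big|\leq A\sum_i(\log i)\|f_i\|_{\ell^1}.
\end{equation}

Let $i^{-2}\leq\tau\leq1$. We apply Proposition \ref{P:Large} three times to $4f_i/\tau$, with $H=t_{i+1}$. Case (ii) covers $j\geq A_42^i$. Case (i) with $m=\lceil A_42^i\rceil$ covers $A_5i\leq j<A_42^i$. Case (i) with $m=\lceil A_5i\rceil$ covers $i+A_6\log i\leq j<A_5i$. Hence $g_i=\sup_{j\geq i+A_6\log i}\sB_jf_i$ satisfies
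\[
|\{g_i>\tau\}|\leq A\|f_i\|_{\ell^1}/\tau\qquad(i^{-2}\leq\tau\leq1).
\]
We sum these bounds as in Stein and Weiss \cite{SW}. Discard the sets $\{g_i>1\}$. The values $g_i\leq i^{-2}$ add up to at most $1$. For the remaining values,
\[
\big\|g_i1_{\{i^{-2}<g_i\leq1\}}\big\|_{\ell^1}\leq A(\log i)\|f_i\|_{\ell^1}.
\]
So $|\{\sum_ig_i>2\}|$ is bounded by the right side of \eqref{Goal}.

There are $O(\log i)$ indices with $i-1\leq j<i+A_6\log i$, and each $\sB_j$ is a contraction on $\ell^1$. By Chebyshev's inequality, the sum of all these terms is at most $1$ outside a set of acceptable size.

Finally, for $j\leq i-2$ only lengths $N<t_{i-1}$ occur. All the corresponding functions $\sB_jf_i$ vanish outside one set of size at most $t_{i-1}|\operatorname{supp}f_i|\leq\|f_i\|_{\ell^1}$. This proves \eqref{Goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Conv}]
By Calder\'on's transference principle \cite{Cal}, Theorem \ref{Thm:Max} holds on $(\Omega,\mu,T)$, with the sum replaced by an integral. Let $f_k=f1_{\{|f|\leq k\}}$ and $g_k=|f-f_k|$. For every choice of the $\sB_j$, it follows that $\sup_j\sB_jg_k\to0$ in measure. By Theorem \ref{Thm:B}, $\sA_Nf_k$ converges almost everywhere to some $f_k^*$. By Fatou's lemma the $f_k^*$ form a Cauchy sequence in $L^1$. Let $f^*$ be its limit.

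First give $\sA_N$ a weight proportional to $1/N$ in $\sB_j$. For $g\geq0$ and $M\geq2$,
\[
\sum_{2\leq N\leq M}\frac{\sA_Ng}N\leq A(\log M)\sup_j\sB_jg,\qquad(\log M)\,\sL_Mg\leq2\sum_{N\leq2M}\frac{\sA_Ng}N.
\]
By \eqref{Abel}, $\sL_Nf_k\to f_k^*$ almost everywhere. So the upper limit of $|\sL_Nf-f^*|$, and the upper limit of the expression in (b), are both at most
\begin{equation}\label{Est:Limsup}
A\sup_j\sB_jg_k+|f^*-f_k^*|
\end{equation}
almost everywhere. Letting $k\to\infty$ proves (a) and (b).

The sequence in (c) splits into finitely many subsequences, each having at most one term in every interval $[t_j,t_{j+1})$. For one such subsequence, include its means among the $\sB_j$. The upper limit of $|\sA_Nf-f^*|$ along it is again bounded by \eqref{Est:Limsup}.
\end{proof}

\section{New Divergence Results for $\sA_N$}\label{S:Div}

In this section $P(n)=a_d(n+\beta)^d+\beta'$ with $\beta,\beta'\in\mathbb Q$, which covers the polynomials in Theorem \ref{Thm:Div}. That theorem will be deduced from a construction on $\Z$.

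\begin{prop}\label{P:Example}
For every large integer $r$ there are a number $H_r\geq r$ and a periodic function $f$ with
\[
0\leq f\leq H_r,\qquad\E f\leq A,\qquad\Log_3H_r\leq Ar\log r,
\]
such that $\max_{r\leq M\leq H_r}\min_{M\leq N\leq M^2}\sA_Nf\geq cr$ on a periodic set of density at least $c$.
\end{prop}

The building block is a thickened set of power residues, as in \cite{BM} and \cite{LaV}. We combine the blocks by a recursion modeled on Carleson's counterexample for the bidisc \cite{Car}, which keeps the number of scales under control.

Let $p\equiv1\bmod d$ be a large prime. The set $U_p=\{P(n):n\not\equiv-\beta\}\subset\Z/p\Z$ is an affine image of the nonzero $d$th powers. It has $(p-1)/d$ elements, each attained $d$ times. We need two consequences of the evaluation of Gauss and Jacobi sums \cite[Chapter 3]{IK}. The nontrivial Fourier coefficients of the uniform probability measure on $U_p$ are $O(p^{-1/2})$, and
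\begin{equation}\label{Jacobi}
|U_p\cap(U_p+y)|=p/d^2+O(\sqrt p)\qquad(p\nmid y).
\end{equation}
If $W$ is a product of distinct such primes, let $U_W$ be the set of integers that lie in $U_p$ modulo every $p\mid W$. For $W$-periodic $g$, let $\sU g(x)$ be the average of $g(x-u)$ over the classes $u\in U_W$ modulo $W$. This does not depend on the choice of the period $W$. If $g$ and $g'$ have coprime periods of this kind, then $\sU(gg')=\sU g\cdot\sU g'$. For $g\geq0$ and $N\geq W$,
\begin{equation}\label{Est:Lower}
\sA_Ng\geq\frac12\prod_{p\mid W}\Big(1-\frac1p\Big)\,\sU g.
\end{equation}

\begin{lemma}\label{L:Block}
Let $r$ be large, $\gamma=1/r$ and $k\geq r$. Let $W$ be a product of $k$ distinct primes $p\equiv1\bmod d$ from $(k^4,2k^4]$. There are $W$-periodic functions $a:\Z\to\{0,1\}$ and $h:\Z\to[0,W]$ such that $Z=\sU h$ is integer valued and the following hold.
\begin{itemize}
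\item[(i)] Each of $\E Z$, $\E Z^2$ and $\PP(Z\geq1)$ equals $\gamma+O(\gamma^2)$.
\item[(ii)] $1\leq\E a+\E h\leq1+A\gamma^2$.
\item[(iii)] The function $b=\sU a$ has variance at most $Ak^{-4}$.
\item[(iv)] If $Z(x)=0$, then $a(x-u)=1$ for all integers $|u|\leq d^{k/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta=\PP(U_W)$, so that $d^{-k}/2\leq\delta\leq d^{-k}$. Put $\ell=\lceil\gamma/\delta\rceil$ and $K=\lfloor d^{k/2}\rfloor$, and note that $\delta K\leq\gamma^2$. Let $h=\delta W1_{[0,\ell)+W\Z}$. Then
\[
Z(x)=\#\{0\leq y<\ell:x-y\in U_W\},\qquad\E Z=\E h=\delta\ell.
\]
By \eqref{Jacobi}, $\PP(U_W\cap(U_W+y))\leq A\delta^2d^{\,\omega(\gcd(y,W))}$. Moreover,
\[
\sum_{0<y<\ell}d^{\,\omega(\gcd(y,W))}\leq\sum_{q\mid W}(d-1)^{\omega(q)}\frac\ell q\leq A\ell.
\]
So $\E Z(Z-1)\leq A\gamma^2$, and (i) follows.

Define $Z'$ like $Z$, but with $K\leq y<\ell-K$, and let $a=1_{\{Z'=0\}}$. Then (iv) is immediate. Property (ii) follows from
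\[
1-Z\leq a\leq1-Z'+Z(Z-1)/2
\]
and $\E(Z-Z')=2\delta K$. Property (iii) follows from the bound on the Fourier coefficients and Parseval's identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Example}]
\emph{The tree.} A \emph{node} is a word in the letters $0$ and $1$, possibly empty, with fewer than $2r^2$ letters and fewer than $r$ ones. A \emph{leaf} is a one-letter extension of a node that is not itself a node. The number $J$ of nodes satisfies $r\leq J\leq(2r^2)^r$. Number the nodes from $1$ to $J$ so that, for every node $\tau$, the nodes beginning with $\tau0$ come before $\tau$ and those beginning with $\tau1$ come after it.

\emph{The scales.} Let $k_1=J$. Given $k_s$, choose $W_s$ as in Lemma \ref{L:Block} with $k=k_s$, which is possible by the prime number theorem for progressions. Put $M_s=W_1\cdots W_s$ and $k_{s+1}=\lceil A\log M_s\rceil$, with $A$ so large that
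\begin{equation}\label{Thick}
|P(n)|\leq d^{k_{s+1}/2}\qquad(1\leq n\leq M_s^2).
\end{equation}
Then $2k_s\leq k_{s+1}\leq Ak_s\log k_s$. So the $W_s$ are pairwise coprime, and $\prod_{p\mid M_J}(1-1/p)\geq1/2$. Also $\sqrt{\log k_{s+1}}\leq\sqrt{\log k_s}+1$, which gives $\log\log M_J\leq4J^2$. Thus $H_r=M_J^2$ satisfies
\[
\Log_3H_r\leq A\log J\leq Ar\log r.
\]

\emph{The function.} If the node $\tau$ has number $s$, let $a_\tau,h_\tau,Z_\tau,b_\tau$ be given by Lemma \ref{L:Block} for $W_s$. By the Chinese remainder theorem, functions attached to different nodes are independent with respect to $\PP$. Put $f_\tau=1$ at each leaf, and at each node put
\[
f_\tau=a_\tau f_{\tau0}+h_\tau f_{\tau1}.
\]
Let $f$ be the function attached to the empty word. Then $0\leq f\leq\prod_s(1+W_s)\leq H_r$. By (ii), for every $\tau$,
\[
1\leq\E f_\tau\leq(1+A\gamma^2)^{2r^2}\leq A_7.
\]

Let $Y_\tau=\sU f_\tau$, so that $Y_\tau=b_\tau Y_{\tau0}+Z_\tau Y_{\tau1}$ at each node. By (i)--(iii), for large $r$ we have $\E b_\tau^2+\E Z_\tau^2\leq1-\gamma/2$ and $\E b_\tau Z_\tau\leq2\gamma$. Hence
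\[
\E Y_\tau^2\leq(1-\gamma/2)\max(\E Y_{\tau0}^2,\E Y_{\tau1}^2)+4\gamma A_7^2.
\]
Induction from the leaves gives $\E Y_\tau^2\leq8A_7^2$. Since $\E Y_\tau\geq1$, the Paley--Zygmund inequality yields
\begin{equation}\label{PZ}
\PP(Y_\tau\geq1/2)\geq c\qquad\text{for every node or leaf }\tau.
\end{equation}

\emph{The good set.} Each $x$ determines a path from the empty word to a leaf. From $\tau$ it moves to $\tau1$ if $Z_\tau(x)\geq1$, and to $\tau0$ otherwise. At each step a one is appended with conditional probability at least $3\gamma/4$. By comparison with a binomial distribution on $2r^2$ trials, the path collects $r$ ones with probability at least $1/2$.

Fix such a path, and let $\tau_1,\dots,\tau_r$ be the nodes at which it appends a one. The functions $Y_{\tau_i0}$ involve only nodes off the path, so \eqref{PZ} holds conditionally on the path. The number of $i$ with $Y_{\tau_i0}\geq1/2$ is at most $r$ and has conditional mean at least $cr$. It follows that, on a periodic set of density at least $c$, the path has $r$ ones and
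\begin{equation}\label{Sum}
\sum_{i=1}^rY_{\tau_i0}(x)\geq cr.
\end{equation}
By (iii), the set where some $b_\tau$ is below $1/2$ has density $O(J^{-3})$. We remove it.

\emph{The lower bound.} Let $x$ be a remaining point, let $s$ be the number of the node $\tau_r$, and let $M_s\leq N\leq M_s^2$. Each node $\tau$ at which the path appends a zero has number greater than $s$, and $Z_\tau(x)=0$. By (iv) and \eqref{Thick}, $a_\tau(x-P(n))=1$ for all $n\leq N$. Unfolding the recursion along the path therefore gives $f(x-P(n))\geq g(x-P(n))$ for $n\leq N$, where
\[
g=\sum_{i=1}^rh_{\tau_1}\cdots h_{\tau_{i-1}}\,a_{\tau_i}\,f_{\tau_i0}.
\]
Only nodes with number at most $s$ occur in $g$, so $g$ has period $M_s$. By \eqref{Est:Lower} and \eqref{Sum},
\[
\sA_Nf(x)\geq\frac14\sU g(x)=\frac14\sum_{i=1}^r\big(Z_{\tau_1}\cdots Z_{\tau_{i-1}}\,b_{\tau_i}\,Y_{\tau_i0}\big)(x)\geq cr.
\]
Since $r\leq M_s\leq H_r$, the proposition follows.
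\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Div}]
The function $u/\log(e+u)$ is increasing, so the hypothesis on $\psi$ gives $\psi(H_r)=o(r)$. For each $k\geq1$ choose a large $r=r_k$ with $\psi(H_r)\leq4^{-k}r$. In particular $r_k\geq4^k$.

By averaging over translations, some $k$ translates of the good set in Proposition \ref{P:Example} cover a set of density at least $1-(1-c)^k$. Let $g_k$ be $2^k/r_k$ times the maximum of the corresponding translates of $f$. Then
\[
g_k\leq H_{r_k},\qquad\E\,g_k\psi(g_k)\leq Ak2^{-k}.
\]

By Rokhlin's lemma there is a tower $B,T^{-1}B,\dots,T^{-(L-1)}B$ of measure as close to $1$ as we wish, where $L$ is an arbitrarily large multiple of the period of $g_k$. Put $F_k(T^{-x}y)=g_k(x)$ for $y\in B$ and $0\leq x<L$, and put $F_k=0$ off the tower. Then $\int F_k\psi(F_k)\,d\mu\leq Ak2^{-k}$. For a suitable tower,
\[
\sup_{M\geq r_k}\ \min_{M\leq N\leq M^2}\sA_NF_k\geq c2^k
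\]
outside a set of measure at most $(1-c)^k+2^{-k}$.

Let $f=\sup_kF_k$. Since $\sum_k\int F_k\,d\mu<\infty$, the supremum is attained almost everywhere, and so
\[
\int f\psi(f)\,d\mu\leq\sum_k\int F_k\psi(F_k)\,d\mu<\infty.
\]
By the Borel--Cantelli lemma, almost every point lies in only finitely many of the exceptional sets. This proves the theorem.
\end{proof}

\end{document}
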